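\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mH}{\mathrm{H}}
\newcommand{\mL}{\mathrm{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\re}{\Re e\,}
\newcommand{\im}{\Im m\,}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

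\begin{document}

\begin{center}
{\bf\LARGE Perfect cloaking of water waves\\[7pt] by a smooth bottom topography}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.4cm}

\noindent\textbf{Abstract.}
We consider time harmonic linear water waves in a three-dimensional ocean of finite depth which contains a fixed rigid structure. In 2014, Porter and Newman gave numerical evidence that a vertical cylinder can be made to scatter no energy at all by reshaping the bottom around it. We prove that such perfect cloaks exist. More precisely, for any Lipschitz structure, any frequency and any finite set of incident directions, we construct a smooth and compactly supported deformation of the bottom, located away from the structure, for which all the corresponding scattered fields decay exponentially. This requires cancelling infinitely many scattering coefficients. First we connect the sea to a resonant chamber by thin ligaments and we tune the chamber with a fixed point procedure. This gives almost invisible bottoms at which the linearised problem is non degenerate. Then we remove the remaining far field exactly with an iteration of Nash--Moser type.

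\section{Introduction}

Whether an object can be hidden from waves is one of the basic questions of scattering theory. Here we study it for surface gravity waves, in the linear theory, on a three-dimensional ocean of finite depth. A fixed rigid structure stands in the water. A distant observer sends plane waves of a given frequency and records what is scattered. At large distances, the scattered field is the sum of an outgoing cylindrical wave and of an exponentially small remainder. We say that the structure is \emph{perfectly cloaked} when the cylindrical wave is absent. A vertical cylinder on a flat bottom never has this property, because the Rellich lemma would force the scattered field to vanish up to the cylinder. In other geometries, the evanescent modes leave room for it.

Porter and Newman \cite{PoNe14} asked whether a vertical circular cylinder can be cloaked by changing the bathymetry around it. Optimising over finite dimensional families of bottoms, they saw the scattered energy decrease towards zero, which they regarded as strong evidence that perfect cloaking is possible in the full three-dimensional theory. Newman \cite{Newm14} made similar computations for cloaks consisting of surrounding bodies. Many designs have followed, see \cite{ZaAl15,DGKM16,IiZA23} and the review \cite{Port17}. They rely on approximate models or on numerical optimisation, and we know of no proof that a perfect bathymetric cloak exists. The closest rigorous constructions deal with finitely many scattering coefficients. They concern two-dimensional channels \cite{BoNT15,ChNT20}, acoustic waveguides \cite{BoCN18,BeBC20,ChHN22,Ches25}, or finitely many directions of observation \cite{BoCN15}. In three dimensions, each incident wave produces infinitely many coefficients.

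In this work, we answer the question of Porter and Newman in the affirmative. The structure can be arbitrary, and a single bottom cloaks it for any prescribed finite set of incident directions.

Our starting point is the technique of Bonnet-Ben Dhia, Chesnel and Nazarov \cite{BoCN18}, whose goal is to make the transmission coefficient of a sound hard waveguide equal to one. The differential of this coefficient with respect to smooth deformations vanishes, so the implicit function theorem does not apply. Their remedy is to attach thin chimneys. At leading order, each chimney acts as a point source whose strength is set by its geometry. This supplies the missing directions, and a fixed point argument absorbs the remainder. Our problem is degenerate in the same way. At first order, a deformation $h$ of the flat bottom scatters the plane wave of direction $d$ into the direction $d'$ with an amplitude proportional to
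\[
(d\cdot d')\int_{\R^2}h(x)\,e^{ik(d-d')\cdot x}\,dx .
\]
This is zero for $d'\perp d$, and it does not depend on $d$ for $d'=d$. In addition, the structure is not small and the conditions to satisfy are infinite in number.

We proceed in three steps. First we write down a model cloak, namely a box with a non local boundary condition which is exactly invisible to the chosen waves. Then we approximate it by true bottoms. Thin ligaments, acting as point sources in the manner of \cite{BoCN18}, connect the sea to a chamber with a multiple resonance, and a fixed point procedure tunes this resonance. Finally, we cancel what is left of the far field by a small deformation in a surrounding annulus.

Several ingredients come from elsewhere. Ligaments were used to cloak large obstacles in monomode waveguides in \cite{ChHN22}, and their asymptotic analysis is classical \cite{Beal73,JoTo06}. The control of a multiple eigenvalue rests on Arnold's transversality condition, as used by Colin de Verdi\`ere \cite{Coli88}. The estimate for the linearised problem uses the algebraic criterion of Aronszajn and Smith \cite{Smit61}. The iteration follows the ideas of Nash and Moser \cite{Nash56,Mose61}.

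The article is organised as follows. Section \ref{SecSetting} contains the notation and the statement of the main result, Theorem \ref{MainTheorem}. In Section \ref{SecModel}, we introduce the model cloak and reduce the theorem to Propositions \ref{PropApprox} and \ref{PropExact}. These are proved in Sections \ref{SecAlmost} and \ref{SecExact}, which are independent of each other. Two limit processes used in Section \ref{SecAlmost} are justified in Section \ref{SecJustif}. We end with some comments and open questions.

\section{Setting}\label{SecSetting}

\subsection{The scattering problem}

We take the depth as unit of length and set $\Om^0:=\{(x,z)\,|\,x\in\R^2,\ z\in(-1;0)\}$. We write $(r,\theta)$ for the polar coordinates of $x$ and $B_R$ for the disk $\{r<R\}$ of $\R^2$. The fluid occupies a connected open set $\Om\subset\{z<0\}$ with Lipschitz boundary. We assume that $\Om$ coincides with $\Om^0$ for $r\ge\rho$ and that its part in $\{r<\rho\}$ is bounded. The free surface $F$ is a relatively open subset of $\partial\Om\cap\{z=0\}$ containing $\{r\ge\rho,\ z=0\}$. The rest of the boundary is rigid. In \cite{PoNe14}, one has $\Om=\Om^0\setminus\{r\le\rho_0\}$ with $\rho_0<\rho$. The velocity potential satisfies (see \cite{KuMV02})
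\begin{equation}\label{Pb}
\begin{array}{|rcll}
\Delta u&=&0&\mbox{ in }\Om\\
\partial_zu&=&Ku&\mbox{ on }F\\
\partial_\nu u&=&0&\mbox{ on }\partial\Om\setminus\overline F,
\end{array}
\end{equation}
where $K>0$ is proportional to the square of the frequency and $\nu$ is the outward normal.

Let $k>0$ solve $k\tanh k=K$. The operator $-\partial_z^2$ on $(-1;0)$, with the conditions $\varphi'(-1)=0$ and $\varphi'(0)=K\varphi(0)$, has eigenvalues $-k^2<0<\kappa_1^2<\kappa_2^2<\dots$. We denote by $\varphi_0,\varphi_1,\dots$ real orthonormal eigenfunctions, $\varphi_0$ being a multiple of $\cosh k(z+1)$. A field is \emph{outgoing} if for large $r$ it has the form
\begin{equation}\label{Outgoing}
\sum_{m\in\mathbb Z}\beta_m\,H^{(1)}_m(kr)\,e^{im\theta}\varphi_0(z)+\tilde u,
\end{equation}
with $\tilde u$ exponentially decaying. The energy that it radiates is proportional to $\sum_m|\beta_m|^2$. Let $\cV$ be the space of complex solutions of $\Delta V+k^2V=0$ in $\R^2$. For $V\in\cV$, the scattering problem consists in finding $u_V$ satisfying (\ref{Pb}) such that $u_V-V\varphi_0$ is outgoing.

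For a real function $h\in\sC_0^\infty(\{r>\rho\})$ with $h<1$, we denote by $\Om(h)$ the domain obtained from $\Om$ by replacing the bottom $z=-1$ with $z=-1+h(x)$ in the region $r>\rho$.

\begin{theorem}\label{MainTheorem}
Let $\Om$ be as above, let $K>0$ and let $d_1,\dots,d_N$ be unit vectors of $\R^2$. Set $w_j(x):=e^{ikd_j\cdot x}$. There is a real function $h\in\sC_0^\infty(\{r>\rho\})$, with $h<1$, such that the scattering problem in $\Om(h)$ is uniquely solvable and $u_{w_j}-w_j\varphi_0$ is exponentially decaying for $j=1,\dots,N$.
\end{theorem}

By complex conjugation, invisibility for $d_j$ implies invisibility for $-d_j$. Therefore we set $p:=2N$, $d_{N+j}:=-d_j$, and we assume that $d_1,\dots,d_p$ are distinct.

\subsection{Reduction to a bounded domain}

Fix an open square $\cC\subset\R^2$, the future chamber, with side $\ell:=\pi\,5^{N-1/2}/k$ and such that $\overline\cC\cap\overline{B_\rho}=\emptyset$. Fix a box $\cB:=(-L;L)^2$ containing $\overline\cC\cup\overline{B_\rho}$, such that $k^2$ is not a Neumann eigenvalue of $-\Delta$ in $\cB$. Define
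\[
\cE:=\R^2\setminus\overline\cB,\qquad r_i:=2L+i\quad(i=0,\dots,7),\qquad Q:=\{r_1<r<r_7\}\times(-1;0).
\]
Let $G$ be a fluid domain equal to $\Om^0$ for $r>r_0$. From now on, $\mH^1(G)$ and the integrals on $G$ or on its free surface $F$ refer to the part where $r<r_7$. All our forms are bilinear. We set
\[
\fa_G(u,v):=\int_G\nabla u\cdot\nabla v-K\int_Fuv-\langle Tu,v\rangle ,
\]
where $T$ is the Dirichlet-to-Neumann operator for outgoing fields on $\{r=r_7\}$. It is symmetric and diagonal in the basis $e^{im\theta}\varphi_n$. One has $\re\langle Tv,\overline v\rangle\le0$ and $\im\langle Tv,\overline v\rangle\ge0$. The last quantity vanishes only if the trace of $v$ has no component on $\varphi_0$.

We call $G$ \emph{well-posed} if $\fa_G$ is invertible, that is, if it induces an isomorphism from $\mH^1(G)$ to its dual. We then define the \emph{response} $\cR_G:\mH^1(Q)^*\to\mH^1(Q)$ by
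\[
\cR_Gf:=u|_Q,\qquad\mbox{where }\ \fa_G(u,v)=f(v|_Q)\quad\forall v\in\mH^1(G).
\]
Responses will be compared in operator norm.

When $G=\om\times(-1;0)$, we write $u=u^0\varphi_0+u^\perp$ with $u^0:=\int_{-1}^0u\varphi_0\,dz$. This decomposition splits $\fa_G$. On $u^0$, one finds the form of the Helmholtz equation in $\om$ with Neumann condition. On $u^\perp$, the form is coercive with a constant independent of $\om$. In particular $\cE\times(-1;0)$ is well-posed \cite{CoKr19}. We denote by $\fa_\cE$ its form and by $\cR_\cE$ its response.

Let $\chi(r)$ be a smooth function equal to $0$ for $r\le r_1$ and to $1$ for $r\ge r_2$. Define
\[
f_V(v):=\int_Q(2\nabla\chi\cdot\nabla V+V\Delta\chi)\,\varphi_0\,v .
\]
This functional depends only on $V|_{B_{r_2}}$, and $u_V=\chi V\varphi_0+\cR_Gf_V$ in $Q$. We set $[u,v]:=\int_{r=r_7}(v\,\partial_ru-u\,\partial_rv)$ and we encode the far field in the form
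\begin{equation}\label{DefPhi}
\Phi(V',V):=[u_{V'}-V'\varphi_0,V\varphi_0]=-f_{V'}(\chi V\varphi_0)-f_V(\cR_Gf_{V'}).
\end{equation}
The second equality is the Green formula in $Q$. If $\beta^j_m$ are the coefficients (\ref{Outgoing}) of $u_{w_j}-w_j\varphi_0$, the Wronskian of the Bessel functions gives
\begin{equation}\label{Coeffs}
\Phi(w_j,J_m(kr)e^{-im\theta})=4i\beta^j_m .
\end{equation}
Thus our goal is to obtain $\Phi(w_j,\cdot)=0$ for $j=1,\dots,N$.

\subsection{Deformations of the bottom}

Suppose that $h$ is compactly supported in a region where the fluid is a flat layer. The change of variables $(x,z)\mapsto(x,(1-h(x))z)$ brings the deformed domain back to $G$ and fixes the free surface. The form becomes $\fa_G+\fb_h$, with
\[
\fb_h(u,v):=\int_G\big((1-h)\nabla^hu\cdot\nabla^hv-\nabla u\cdot\nabla v\big),\qquad
\nabla^h:=\Big(\nabla_x+\frac{z\nabla h}{1-h}\,\partial_z\,,\ \frac{\partial_z}{1-h}\Big).
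\]
The form $\fb_h$ makes sense for complex $h$ small in $\sC^1$. It is holomorphic in $h$, and it involves $\nabla u$, $\nabla v$ only above the support of $h$. If $h$ is real and $u$, $v$ solve the transformed homogeneous problem above a neighbourhood of the support of $\dot h$, we have the Hadamard formula
\begin{equation}\label{Hadamard}
\frac{d}{dt}\,\fb_{h+t\dot h}(u,v)\Big|_{t=0}=-\int_{\R^2}\dot h\,(\nabla^hu\cdot\nabla^hv)|_{z=-1}\,dx .
\end{equation}
To see it, differentiate in the physical domain. The right hand side comes from the motion of the bottom. The variations of the transported functions vanish on the free surface, so their contribution is zero by the equations.

\section{A model cloak}\label{SecModel}

For $f\in\mH^1(Q)^*$, let $\psi_f$ solve $\fa_\cE(\psi_f,\cdot)=f$. Near $\partial\cB$, the function $\psi_f^0$ solves a homogeneous Neumann problem in a polygonal domain. Hence it is H\"older continuous on $\partial\cB$, with a norm bounded by $C\|f\|$. For a real measure $g$ on $\partial\cB$, define $y[g]\in\mH^1(Q)$ by
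\begin{equation}\label{Defy}
f(y[g])=\int_{\partial\cB}\psi^0_f\,dg\qquad\forall f\in\mH^1(Q)^* .
\end{equation}
If $g\in\mL^2(\partial\cB)$, the symmetry of $\fa_\cE$ shows that $y[g]$ is the outgoing field in $\cE\times(-1;0)$ with Neumann datum $g\varphi_0$. By equicontinuity, weak convergence of measures implies convergence of $y[g]$ in $\mH^1(Q)$.

For $Y=(Y_1,\dots,Y_p)\in\mH^1(Q)^p$, let $\Gamma(Y)$ be the real symmetric matrix such that
\[
\xi^\top\Gamma(Y)\xi=\im\langle T(\xi\cdot Y),\overline{\xi\cdot Y}\rangle\qquad\forall\xi\in\R^p .
\]
We will use twice the following fact. Let $\fa$ be a symmetric form such that $\fa+\langle T\cdot,\cdot\rangle$ is real, let $\mu_1,\dots,\mu_p$ be real functionals, and assume that $\fa(Y_a,\cdot)=\mu_a$. Then the matrix $(\mu_a(Y_b))$ is symmetric, and testing with $\overline{\xi\cdot Y}$ gives
\begin{equation}\label{Flux}
\im(\mu_a(Y_b))_{a,b}=\Gamma(Y).
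\end{equation}

Let $U_1,\dots,U_p$ be the real and imaginary parts of $w_1,\dots,w_N$. With $\nu$ directed to the exterior of $\cE$, set
\[
g_a:=\partial_\nu U_a|_{\partial\cB},\qquad y_a:=y[g_a],\qquad M_{ab}:=\int_{\partial\cB}g_aU_b,\qquad Z_{ab}:=M_{ab}-\int_{\partial\cB}g_a\,y_b^0 .
\]
The Green formula in $\cB$ shows that $M$ is symmetric. The $g_a$ are linearly independent because $k^2$ is not a Neumann eigenvalue of $\cB$. By (\ref{Flux}) and unique continuation, $\im Z=-\Gamma(y)$ is negative definite. So there is $\sigma_0>0$ such that $Z+\sigma$ is invertible for all complex symmetric matrices $\sigma$ with $|\sigma|\le\sigma_0$. The \emph{model cloak} is the family of operators
\begin{equation}\label{Model}
\cR^*(\sigma)f:=\cR_\cE f+\sum_{a,b=1}^p\big((Z+\sigma)^{-1}\big)_{ab}\,f(y_b)\,y_a .
\end{equation}

Let us describe the corresponding fields for $\sigma=0$. If $V$ solves the Helmholtz equation in a disk $B_R$ with $R>r_2$, then $\chi V\varphi_0+\cR^*(0)f_V=P_V\varphi_0$, where $P_V$ is the unique solution of
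\begin{equation}\label{ModelPb}
\begin{array}{|l}
P_V-V\mbox{ extends to an outgoing solution of the Helmholtz equation in }\cE,\\[3pt]
\partial_\nu P_V=\sum_a\xi_ag_a\ \mbox{ on }\partial\cB\quad\mbox{ for some }\xi\in\mathbb C^p,\qquad\big(\int_{\partial\cB}g_aP_V\big)_a=M\xi .
\end{array}
\end{equation}
Indeed, these equations amount to $P_V\varphi_0=\chi V\varphi_0+\psi_{f_V}+\xi\cdot y$ with $\xi=\xi(V):=Z^{-1}(f_V(y_a))_a$. If $V$ is a combination of the $U_a$, then (\ref{ModelPb}) holds with $P_V=V$, and $\xi(V)$ is the vector of coordinates of $V$. Thus the model is invisible to $w_1,\dots,w_N$. Denoting by $\Phi^*$ the form (\ref{DefPhi}) associated with $\cR^*(\sigma)$, we have at $\sigma=0$
\begin{equation}\label{ModelDiff}
\Phi^*(w_j,\cdot)=0,\qquad\partial_\sigma\Phi^*(V',V)[\dot\sigma]=\xi(V)^\top\dot\sigma\,\xi(V').
\end{equation}

We call \emph{$\eta$-approximation} of the model a family of well-posed domains $\Om(h^\sigma)$, indexed by the real symmetric matrices with $|\sigma|<\sigma_0$, such that:
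\begin{itemize}
\item[--] $h^\sigma\in\sC_0^\infty(\{\rho<r<r_0\})$ is real and $h^\sigma<1$;
\item[--] the responses $\cR(\sigma)$ extend holomorphically to the complex symmetric matrices with $|\sigma|<\sigma_0$, and $\|\cR(\sigma)-\cR^*(\sigma)\|\le\eta$ there.
\end{itemize}
Theorem \ref{MainTheorem} follows from the next two results.

\begin{proposition}\label{PropApprox}
For all $\eta>0$, there is an $\eta$-approximation of the model.
\end{proposition}

\begin{proposition}\label{PropExact}
There is $\eta>0$ with the following property. For any $\eta$-approximation, one can find a real $\sigma$ and a real $h\in\sC_0^\infty(\{r>r_0\})$, with $|h|<1$, such that $\Om(h^\sigma+h)$ is well-posed and satisfies $\Phi(w_j,\cdot)=0$ for $j=1,\dots,N$.
\end{proposition}

\section{Construction of almost invisible bottoms}\label{SecAlmost}

In this section, we prove Proposition \ref{PropApprox}. We first work with vertical walls and turn them into smooth ridges at the end.

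\subsection{The chamber}

\begin{lemma}\label{LemChamber}
The number $k^2$ is a Neumann eigenvalue of $-\Delta$ in $\cC$ of multiplicity $p$. There are real orthonormal eigenfunctions $X_1,\dots,X_p$ which are linearly independent on each segment of one side of $\cC$. Moreover, there is a linear map $\tau\mapsto h_\tau$, from the real symmetric matrices to the real functions of $\sC_0^\infty(\cC)$, such that
\begin{equation}\label{Dual}
-\varphi_0(-1)^2\int_\cC h_\tau\,\nabla X_a\cdot\nabla X_b\,dx=\tau_{ab},\qquad a,b=1,\dots,p.
\end{equation}
\end{lemma}
\begin{proof}
Choose coordinates in which $\cC=(0;\ell)^2$. The eigenfunctions are
\[
X_a=2\ell^{-1}\cos(m_a\pi x_1/\ell)\cos(n_a\pi x_2/\ell)\qquad\mbox{ with }\quad m_a^2+n_a^2=5^{2N-1}.
\]
By Jacobi's two-square theorem, this equation has $8N$ solutions in $\mathbb Z^2$. None lies on the axes, so exactly $2N$ have positive entries. The $m_a$ are distinct, which gives the independence on the side $x_2=0$.

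For (\ref{Dual}), it suffices to show that the products $\nabla X_a\cdot\nabla X_b$, $a\le b$, are linearly independent. Such a product is a combination of cosines with the frequencies $(|m_a\pm m_b|,|n_a\pm n_b|)$. The coefficient of $(m_a+m_b,n_a+n_b)$ is a non zero multiple of $m_am_b+n_an_b>0$. Since a chord which is not a diameter is determined by its midpoint, this frequency determines $\{a,b\}$. In a non trivial linear relation, consider a pair that occurs and maximises $m_a+m_b+n_a+n_b$. Its top frequency appears in no other term, which is absurd.
\end{proof}

We extend $\tau\mapsto h_\tau$ to complex symmetric matrices by linearity.

\subsection{The ligaments and their asymptotic effect}

Consider finitely many disjoint smooth simple arcs $\cL_i$, each joining a point $x_i'\in\partial\cC$ to a point $x_i\in\partial\cB$ through $\cB\setminus(\overline\cC\cup\overline{B_\rho})$. We assume that these points are not corners, that the arcs are straight and normal to the boundary near their ends, and that their lengths satisfy $\sin(k\ell_i)\ne0$. Given numbers $c_i>0$, define the measures
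\begin{equation}\label{Measures}
g_a':=\sum_i\frac{k\,c_i}{\sin(k\ell_i)}\,X_a(x_i')\,\delta_{x_i}
\end{equation}
and set $y'_a:=y[g_a']$.

\begin{lemma}\label{LemDensity}
The arcs and the $c_i$ can be chosen so that $y'$ is as close to $y$ as we wish in $\mH^1(Q)^p$.
\end{lemma}
\begin{proof}
Using Riemann sums, approximate the vector measure $(g_a)_a$ by $\sum_{j=1}^n\mathbf g_j\delta_{\hat x_j}$, where $\mathbf g_j\in\R^p$ and the $\hat x_j$ are non corner points of $\partial\cB$ in counterclockwise order. Take $n$ disjoint segments, also in counterclockwise order, inside the side of $\cC$ given by Lemma \ref{LemChamber}. The $j$-th segment contains $p$ points $x'$ for which the vectors $(X_a(x'))_a$ form a basis of $\R^p$. Expand $\mathbf g_j$ in this basis and discard the points whose coefficient is zero. To the remaining ones associate, in the same order, distinct points of $\partial\cB$ very close to $\hat x_j$. We obtain measures $\sum_i\lambda_iX_a(x_i')\delta_{x_i}$, with $\lambda_i\neq0$, whose fields are close to the $y_a$.

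The $x_i'$ and the $x_i$ have the same cyclic order, so they can be joined by disjoint arcs in $\cB\setminus\overline\cC$. A compactly supported diffeomorphism of this region moves the arcs off $\overline{B_\rho}$. By adding a meander in a small disk, we give $\sin(k\ell_i)$ the sign of $\lambda_i$. Finally we take $c_i:=\lambda_i\sin(k\ell_i)/k$.
\end{proof}

Fix these data. Let $\om^\eps$ be the union of $\cE$, of $\cC$ and of the tubes of width $\eps c_i$ around the $\cL_i$. Set $G^\eps:=\om^\eps\times(-1;0)$. We deform the bottom of the chamber by $h_\tau$. To isolate the resonance, introduce
\[
\mu_a(v):=\int_{\cC\times(-1;0)}X_a\varphi_0\,v,\qquad
\tilde\fa^\eps_\tau(u,v):=\fa_{G^\eps}(u,v)+\fb_{h_\tau}(u,v)+\sum_{a=1}^p\mu_a(u)\mu_a(v).
\]
When $\tilde\fa^\eps_\tau$ is invertible, we denote by $\tilde\cR^\eps(\tau)$ its response and by $Y^\eps_a(\tau)$ the solution of $\tilde\fa^\eps_\tau(Y,\cdot)=\mu_a$. We also set $Z^\eps(\tau):=(\delta_{ab}-\mu_a(Y^\eps_b(\tau)))_{a,b}$. The following result is proved in \S\ref{ParaLig}.

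\begin{proposition}\label{PropAsym}
There are $\tau_0,\eps_0,C>0$ such that $\tilde\fa^\eps_\tau$ is invertible for $\eps\le\eps_0$ and for complex symmetric $\tau$ with $|\tau|\le\tau_0$. Moreover,
\begin{align}
\|\tilde\cR^\eps(\tau)-\cR_\cE\|&\le C\,\eps^{1/2},\label{As1}\\
|Z^\eps(\tau)-\tau|&\le C\,(|\tau|^2+\eps^{1/2}),\label{As2}\\
\|\eps^{-1}Y^\eps_a(\tau)-y_a'\|_{\mH^1(Q)}&\le C\,(|\tau|+\eps^{1/4}).\label{As3}
\end{align}
\end{proposition}

The equation $(\fa_{G^\eps}+\fb_{h_\tau})(u,\cdot)=f$ is equivalent to $\tilde\fa^\eps_\tau(u,\cdot)=f+\sum_a\xi_a\mu_a$ with $\xi_a=\mu_a(u)$. By symmetry, the last condition reads $Z^\eps(\tau)\xi=(f(Y^\eps_a(\tau)))_a$. Hence $\fa_{G^\eps}+\fb_{h_\tau}$ is invertible as soon as $Z^\eps(\tau)$ is, and its response is
\begin{equation}\label{Schur}
\cR^\eps(\tau)f=\tilde\cR^\eps(\tau)f+\sum_{a,b=1}^p\big(Z^\eps(\tau)^{-1}\big)_{ab}\,f(Y_b^\eps(\tau))\,Y_a^\eps(\tau).
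\end{equation}

\subsection{The fixed point procedure}

Compare (\ref{Schur}) with (\ref{Model}). Since $Y^\eps$ is of order $\eps$ in $Q$, we need $Z^\eps\approx\eps^2Z$. This is far beyond the accuracy of (\ref{As2}). However, the real part of $Z^\eps$ can be imposed exactly, and the conservation of energy then takes care of the imaginary part. So we look for a real symmetric $\tau$ such that
\[
\tau=\mathscr F^\eps(\tau),\qquad\mathscr F^\eps(\tau):=\tau-\re Z^\eps(\tau)+\eps^2\,\re Z .
\]
The map $Z^\eps$ is holomorphic. From (\ref{As2}) and the Cauchy inequalities, its differential is $\mathrm{Id}+O(\eps^{1/4})$ for $|\tau|\le2\eps^{1/4}$. Also $|\mathscr F^\eps(\tau)|\le C\eps^{1/2}$ for $|\tau|\le\eps^{1/4}$. Thus, for small $\eps$, the map $\mathscr F^\eps$ is a contraction of the real ball $\{|\tau|\le\eps^{1/4}\}$. Let $\tau^\eps$ be its fixed point. According to (\ref{Flux}),
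\[
\eps^{-2}Z^\eps(\tau^\eps)=\re Z-i\,\Gamma\big(\eps^{-1}Y^\eps(\tau^\eps)\big).
\]
With (\ref{As3}), we deduce that, uniformly for complex $|\sigma|\le\sigma_0$,
\[
\eps^{-2}Z^\eps(\tau^\eps+\eps^2\sigma)\to\re Z-i\,\Gamma(y')+\sigma,\qquad\eps^{-1}Y^\eps(\tau^\eps+\eps^2\sigma)\to y'\qquad\mbox{ as }\eps\to0.
\]
Recall that $Z=\re Z-i\,\Gamma(y)$. Given $\eta>0$, first use Lemma \ref{LemDensity} to make $y'$ close to $y$, and then take $\eps$ small. By (\ref{As1}) and (\ref{Schur}), the form $\fa_{G^\eps}+\fb_{h_\tau}$ is invertible for $\tau=\tau^\eps+\eps^2\sigma$, and
\begin{equation}\label{Half}
\|\cR^\eps(\tau^\eps+\eps^2\sigma)-\cR^*(\sigma)\|\le\eta/2\qquad\mbox{ for }|\sigma|\le\sigma_0 .
\end{equation}
We fix such an $\eps$, small enough to have also $|\fb_{h_\tau}(u,\overline u)|\le\frac12\|\nabla u\|^2_{\mL^2}$ for these $\tau$.

\subsection{From walls to ridges}

Set $\Sigma:=\partial\om^\eps$. Vertical walls of zero thickness erected along $\Sigma$ cut $\Om$ into $G^\eps$ and finitely many closed Lipschitz basins. One of these basins contains the structure. Let us make sure that none of them is resonant.

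In a given basin, the real solutions of the homogeneous problem form a finite dimensional space $\mathcal N$. Take a non zero smooth function $h_\flat\ge0$, compactly supported in the horizontal section of the basin and outside $\overline{B_\rho}$. Raise the bottom by $t\,h_\flat$. By (\ref{Hadamard}), the derivative of the form at $t=0$, restricted to $\mathcal N$, is $u\mapsto-\int h_\flat|\nabla u|^2_{z=-1}\,dx$. It is negative definite. Indeed, if $\nabla u=0$ on a piece of the bottom, then $u$ is constant by unique continuation, and $u=0$ because $K>0$. The Schur complement of the perturbed form on $\mathcal N$ equals $t$ times this derivative, up to $O(t^2)$. So the form is invertible for small $t>0$.

Let $h_1$ be the sum of these small deformations over the basins, and let $G_{\rm w}$ be the domain $\Om(h_1)$ cut by the walls. For $\tau$ in the compact set $\mathcal T:=\{\tau^\eps+\eps^2\sigma\,|\,|\sigma|\le\sigma_0\}$, the form $\fa_{G_{\rm w}}+\fb_{h_\tau}$ is invertible and its response is $\cR^\eps(\tau)$. The next lemma is proved in \S\ref{ParaRidges}.

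\begin{lemma}\label{LemRidges}
There is a smooth function $h_2$, with $0\le h_2<1$ and supported in an arbitrarily small neighbourhood of $\Sigma$, such that for all $\tau\in\mathcal T$ the form $\fa_{\Om(h_1+h_2)}+\fb_{h_\tau}$ is invertible and its response is within $\eta/2$ of $\cR^\eps(\tau)$.
\end{lemma}

Set $h^\sigma:=h_1+h_2+h_{\tau^\eps+\eps^2\sigma}$. The three terms have disjoint supports. By (\ref{Half}), the domains $\Om(h^\sigma)$ form an $\eta$-approximation of the model. This proves Proposition \ref{PropApprox}.

\section{Construction of perfectly invisible bottoms}\label{SecExact}

In this section, we prove Proposition \ref{PropExact}. Let $\eta_1$ be a small number and consider an $\eta$-approximation with $\eta\le\eta_1$. For $R\in[r_5;r_6]$, we say that a real pair $(\sigma,h)$ is \emph{$R$-admissible} if $h$ is smooth, supported in $\{r_3\le r\le R\}$, and
\[
|\sigma|+\|h\|_{\sC^{2p+5}}\le\eta_1 .
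\]
The constants below depend neither on $R$, nor on the pair, nor on the approximation, nor on the small numbers $\eta$, $\eta_1$. For $\bV=(V_1,\dots,V_N)\in\cV^N$, we set $\|\bV\|_R:=\|\bV\|_{\mH^{p+1}(B_R)}$.

\subsection{The differential of the far field}

Let $\mathrm B_h:\mH^1(Q)\to\mH^1(Q)^*$ be the operator associated with $\fb_h$. For small $h$, the operator $\mathrm{Id}+\cR(\sigma)\mathrm B_h$ is invertible, so $\Om(h^\sigma+h)$ is well-posed. After the change of variables, its total fields are given in $Q$ by
\begin{equation}\label{Fields}
u_V^{\sigma,0}=\chi V\varphi_0+\cR(\sigma)f_V,\qquad
u^{\sigma,h}_V=u_V^{\sigma,0}-(\mathrm{Id}+\cR(\sigma)\mathrm B_h)^{-1}\cR(\sigma)\mathrm B_hu_V^{\sigma,0}.
\end{equation}
Testing the equation for $u^{\sigma,h'}_{V'}-u^{\sigma,h}_{V'}$ with $u_V^{\sigma,h}$, we find
\begin{equation}\label{Increment}
\Phi^{\sigma,h'}(V',V)-\Phi^{\sigma,h}(V',V)=(\fb_{h'}-\fb_h)(u^{\sigma,h'}_{V'},u_V^{\sigma,h}).
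\end{equation}
By (\ref{DefPhi}), (\ref{Fields}) and (\ref{Increment}), the map $(\sigma,h)\mapsto\Phi^{\sigma,h}(w_j,V)$ extends holomorphically to a fixed ball of complex pairs, where $h$ is measured in $\sC^1$ and supported in $\{r_3\le r\le R\}$. On this ball, it is bounded by $C\|V\|_{\mH^1(B_R)}$. The same bound then holds for its first and second derivatives on a smaller ball.

We gather the quantities to cancel in the $\R$-linear functional
\[
\Psi(\sigma,h)[\bV]:=\re\sum_{j=1}^N\Phi^{\sigma,h}(w_j,V_j).
\]
From (\ref{Increment}) and (\ref{Hadamard}), its differential with respect to $(\sigma,h)$ is
\begin{equation}\label{Diff}
d\Psi(\dot\sigma,\dot h)[\bV]=\mathrm{tr}(\dot\sigma\,S(\bV))-\int\dot h\,E(\bV)\,dx,\qquad
E(\bV):=\re\sum_{j=1}^N\big(\nabla^hu^{\sigma,h}_{w_j}\cdot\nabla^hu^{\sigma,h}_{V_j}\big)|_{z=-1},
\end{equation}
for some real symmetric matrix $S(\bV)$. For the model, write $P_j:=P_{V_j}$. The analogous objects are
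\[
E^*(\bV):=\varphi_0(-1)^2\,\re\sum_{j=1}^N\nabla w_j\cdot\nabla P_j,\qquad
S^*(\bV):=\mbox{symmetric part of }\re\sum_{j=1}^N\xi(w_j)\,\xi(V_j)^\top .
\]

\begin{lemma}\label{LemCompare}
For an $R$-admissible pair, we have $|S(\bV)-S^*(\bV)|\le C\eta_1\|\bV\|_R$. Moreover, in $\{r_3\le r\le r_6\}$,
\begin{equation}\label{Compare}
E(\bV)=E^*(\bV)+\re\sum_{j=1}^N\mathbf b_j\cdot\nabla P_j+E'(\bV),
\end{equation}
where $\|\mathbf b_j\|_{\sC^{2p}}\le C\eta_1$ and $\|E'(\bV)\|_{\sC^{2p}}\le C\eta_1\|\bV\|_R$.
\end{lemma}
\begin{proof}
The estimate for $S$ follows from (\ref{ModelDiff}) and the Cauchy inequalities.

Set $Q':=\{r_3\le r\le r_6\}\times[-1;0]$. The functions $(P_V-V)\varphi_0$ and $u_V^{\sigma,0}-P_V\varphi_0$ solve the homogeneous problem in the flat layer $r_2<r<r_7$. Their norms in any $\sC^n(Q')$ are therefore bounded by $C_n\|V\|_{\mH^1(B_R)}$ and $C_n\eta_1\|V\|_{\mH^1(B_R)}$ respectively.

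Let $c$ be a coefficient of $\nabla^h-\nabla$ or of $\fb_h$. It vanishes for $r\ge R$. The Taylor formula and the interior estimates for the Helmholtz equation give, for $r<R$ and $|\alpha|\le2p+4$,
\[
|\partial^\alpha c|\le C\eta_1(R-r)^{2p+4-|\alpha|},\qquad|\partial^\alpha V|\le C(R-r)^{-1-|\alpha|}\|V\|_{\mL^2(B_R)} .
\]
Hence $\|c\,\nabla u_V^{\sigma,0}\|_{\sC^{2p+2}}\le C\eta_1\|V\|_{\mH^1(B_R)}$. By (\ref{Fields}), the difference $u_V^{\sigma,h}-u_V^{\sigma,0}$ obeys the same bound in $\mH^1(Q)$. In the layer $r_2<r<r_7$, it solves an elliptic conormal problem whose data, in divergence form, are sums of such products. The Schauder estimates \cite{AgDN59} yield the same bound in $\sC^{2p+1}(Q')$. Altogether,
\[
\|\nabla^hu_V^{\sigma,h}-\nabla(P_V\varphi_0)\|_{\sC^{2p}(Q')}\le C\eta_1\|V\|_{\mH^1(B_R)} .
\]
Apply this with $V=V_j$ and with $V=w_j$, for which $P_V=w_j$. Since $\varphi_0'(-1)=0$, we obtain (\ref{Compare}).
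\end{proof}

\subsection{A lower bound for the transposed differential}

Introduce the finite dimensional real space
\[
\cK:=\Big\{\bV\,\Big|\,V_j=\sum_{l=1}^N(b_{jl}w_l+c_{jl}\overline{w_l})\ \mbox{ with }\ b_{lj}=-b_{jl},\ \ \overline{c_{lj}}=-c_{jl}\Big\}.
\]
If all the $V_j$ are combinations of the $U_a$, then $S^*(\bV)=0$ means that $\re\sum_jw_j(x)V_j(x')$ is antisymmetric in $(x,x')$. This happens if and only if $\bV\in\cK$. The directions of $\cK$ correspond to reciprocity and to the conservation of energy, and we deal with them in \S\ref{ParaEnergy}. Let $\cV'$ be the orthogonal complement of $\cK$ in $\cV^N$ for the real inner product of $\mL^2(B_{r_0})^N$. Set $A_R:=\{r_4<r<R\}$.

\begin{lemma}\label{LemLower}
If $\eta_1$ is small enough, then for all $R$-admissible pairs
\begin{equation}\label{Lower}
\|\bV\|_R\le C\big(\|E(\bV)\|_{\mH^{2p-1}(A_R)}+|S(\bV)|\big)\qquad\forall\bV\in\cV' .
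\end{equation}
\end{lemma}
\begin{proof}
Define
\[
\tn{E}_R:=\sum_{n=0}^{p-1}\|\Delta^nE\|_{\mH^{p-n}(A_R)}\le C\,\|E\|_{\mH^{2p-1}(A_R)} .
\]
If $P$ solves the Helmholtz equation, then $\Delta(c\,P)=(\Delta c-k^2c)P+2\nabla c\cdot\nabla P$, so each Laplacian costs only one derivative of $P$. Consequently $\tn{\mathbf b\cdot\nabla P}_R\le C\|\mathbf b\|_{\sC^{2p}}\|P\|_{\mH^{p+1}(A_R)}$. With Lemma \ref{LemCompare}, this gives $\tn{E(\bV)-E^*(\bV)}_R\le C\eta_1\|\bV\|_R$. It is therefore enough to prove
\begin{equation}\label{LowerModel}
\|\bV\|_R\le C\big(\tn{E^*(\bV)}_R+|S^*(\bV)|\big)\qquad\forall\bV\in\cV' .
\end{equation}

\noindent$\star$ We first establish (\ref{LowerModel}) up to a lower order term. Set $\Xi_j:=\nabla w_j\cdot\nabla P_j$ and $\Xi_{N+j}:=\overline{\Xi_j}$, so that $E^*$ is a constant multiple of $\Xi_1+\dots+\Xi_p$. Each $\Xi_l$ is the product of $e^{ikd_l\cdot x}$ with a solution of the Helmholtz equation. Hence $\Delta\Xi_l=D_l\Xi_l$, where $D_l:=2ik\,d_l\cdot\nabla$. It follows that, for $j=1,\dots,N$,
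\begin{equation}\label{Separate}
\prod_{l\ne j}(\Delta-D_l)\,(\Xi_1+\dots+\Xi_p)=\prod_{l\ne j}(D_j-D_l)\,\Xi_j=w_j\,\Lambda_jP_j .
\end{equation}
Here $\Lambda_j$ is an operator of order $p$ with constant coefficients. Its principal symbol is a non zero multiple of
\[
\Lambda_j^0(\zeta):=(d_j\cdot\zeta)\prod_{l\ne j}\big((d_j-d_l)\cdot\zeta\big).
\]
The left hand side of (\ref{Separate}) is a combination of derivatives of order $p-1-n$ of $\Delta^nE^*$, $n=0,\dots,p-1$. So $\|\Lambda_jP_j\|_{\mH^1(A_R)}\le C\tn{E^*}_R$.

The polynomial $\Lambda_j^0$ is a product of non zero real linear forms, so it does not vanish at $\zeta=(1,\pm i)$. By matching the values at these two points, we can write any homogeneous polynomial of degree $p+1$ as a combination of $\zeta_1\Lambda^0_j$ and $\zeta_2\Lambda^0_j$, plus a multiple of $\zeta_1^2+\zeta_2^2$. Since $\Delta P_j=-k^2P_j$, we get identities with constant coefficients
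\begin{equation}\label{FiniteType}
\partial^\alpha P_j=\mathbf c_\alpha\cdot\nabla(\Lambda_jP_j)+\sum_{|\alpha'|\le p}c_{\alpha\alpha'}\,\partial^{\alpha'}P_j\qquad\mbox{ for }|\alpha|=p+1 .
\end{equation}
Using interior regularity for $V_j$ in $B_{r_4}$ and for $P_j-V_j$ in $A_R$, we conclude that
\begin{equation}\label{Semi}
\|\bV\|_R\le C\big(\tn{E^*(\bV)}_R+\|\bV\|_{\mH^p(B_R)}\big).
\end{equation}

\noindent$\star$ Assume now that (\ref{LowerModel}) fails. There are $R_n\to R$ and $\bV^n\in\cV'$ with $\|\bV^n\|_{R_n}=1$, for which the right hand side tends to zero. A subsequence of $\bV^n(R_n\,\cdot)$ converges in $\mH^p(B_1)$, and the limit is not zero by (\ref{Semi}). We obtain a non zero solution $\bV$ of the Helmholtz equation in $B_R$, orthogonal to $\cK$, such that $E^*(\bV)=0$ in $A_R$ and $S^*(\bV)=0$.

By (\ref{Separate}), $\Lambda_jP_j=0$ in $A_R$. Then (\ref{FiniteType}) shows that the vector $\mathbf P$ of the derivatives of $P_j$ of order at most $p$ satisfies $\partial_1\mathbf P=\mathrm A_1\mathbf P$ and $\partial_2\mathbf P=\mathrm A_2\mathbf P$, with constant matrices $\mathrm A_1$, $\mathrm A_2$. Thus $P_j$ coincides locally with an entire function. By analytic continuation, this function belongs to $\cV$ and equals $P_j$ in the connected set $\cE\cap B_R$.

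The outgoing field $P_j-V_j$ therefore extends to a solution in all of $\R^2$, so it is zero. Now (\ref{ModelPb}) says that $V_j-\sum_a\xi_a(V_j)U_a$ satisfies the Neumann condition on $\partial\cB$. By the choice of $\cB$, this function vanishes. So each $V_j$ is a combination of the $U_a$, and $S^*(\bV)=0$ implies $\bV\in\cK$. This is a contradiction.
\end{proof}

\subsection{The iterative procedure}

We fix $\eta_1$ as in Lemma \ref{LemLower}. The right inverse of the differential provided by (\ref{Lower}) loses derivatives. We compensate for this by mollifying, and we let the support grow slightly at each step.

\medskip\noindent$\star$ \emph{One step.} Let $(\sigma,h)$ be $R$-admissible. Let $\fe$ be the norm of the restriction of $\Psi(\sigma,h)$ to $\cV'$, computed with $\|\cdot\|_R$. By (\ref{Lower}) and the Hahn--Banach theorem, there are a real functional $\gamma$ on $\mH^{2p-1}(A_R)$ and a real symmetric matrix $\dot\sigma$, both of norm at most $C\fe$, such that
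\[
\Psi(\sigma,h)[\bV]=\langle\gamma,E(\bV)\rangle-\mathrm{tr}(\dot\sigma\,S(\bV))\qquad\forall\bV\in\cV' .
\]
Let $\delta>0$ satisfy $R+\delta\le r_6$ and let $0<\lambda\le\delta/2$. Let $\Upsilon_\lambda$ be a standard even mollifier supported in $B_\lambda$, and set $\dot h(x):=\langle\gamma,\Upsilon_\lambda(x-\cdot)\rangle$. This function is smooth and supported in $\{r_3\le r\le R+\delta\}$. It satisfies
\begin{equation}\label{Mollified}
\|\dot h\|_{\sC^q}\le C_q\,\lambda^{-q-2p}\,\fe\qquad\forall q\ge0 .
\end{equation}
From (\ref{Diff}), we get for $\bV\in\cV'$
\[
\Psi(\sigma,h)[\bV]+d\Psi(\dot\sigma,\dot h)[\bV]=\langle\gamma,E(\bV)-\Upsilon_\lambda*E(\bV)\rangle .
\]
The right hand side is bounded by $C\fe\lambda\|E(\bV)\|_{\mH^{2p}(\{r_3<r<R+\delta/2\})}$. By (\ref{Compare}) and interior estimates, the last norm is at most $C\delta^{-p}\|\bV\|_{R+\delta}$. If the new pair $(\sigma+\dot\sigma,h+\dot h)$ is $(R+\delta)$-admissible, the Taylor remainder is bounded by $C(|\dot\sigma|+\|\dot h\|_{\sC^1})^2\|\bV\|_{R+\delta}$. Hence the new residual $\fe'$, computed with $\|\cdot\|_{R+\delta}$, satisfies
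\begin{equation}\label{Step}
\fe'\le C_*\big(\lambda\,\delta^{-p}+\lambda^{-4p-2}\,\fe\big)\,\fe .
\end{equation}

\noindent$\star$ \emph{Convergence.} Start from $(\sigma,h)=(0,0)$ and $R=r_5$. By (\ref{DefPhi}) and (\ref{ModelDiff}), the initial residual satisfies $\fe_0\le\overline\fe:=C\eta$. At step $n\ge0$, take
\[
\delta_n:=2^{-n-1},\qquad\lambda_n:=\vartheta\,2^{-n}\delta_n^p,
\]
where $\vartheta\in(0;1/2]$ is to be fixed. The radii stay below $r_6$. We have $\lambda_n^{-4p-2}=C_\vartheta2^{\varkappa n}$ with $\varkappa:=(p+1)(4p+2)$. Choose first $\vartheta$, then $\eta$, so small that $C_*(\vartheta+C_\vartheta\overline\fe)\le2^{-\varkappa-1}$. As long as the pairs are admissible, (\ref{Step}) gives by induction
\[
\fe_n\le\overline\fe\;2^{-(\varkappa+1)n-n(n-1)/2}.
\]
This sequence decays faster than any geometric one. By (\ref{Mollified}), the increments are summable in every $\sC^q$, with a sum bounded by $C_q'\eta$. Taking $q=2p+5$ and decreasing $\eta$ if necessary, we see that admissibility is preserved at each step. The iterates converge to an $r_6$-admissible pair $(\sigma,h)$, with $h$ smooth and $|\sigma|+\|h\|_{\sC^1}\le C\eta$, such that
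\begin{equation}\label{OnVprime}
\Psi(\sigma,h)[\bV]=0\qquad\forall\bV\in\cV' .
\end{equation}

\subsection{The remaining conditions}\label{ParaEnergy}

As in \cite{BoCN18}, the last conditions follow from conservation laws and smallness. Let $\|\Psi\|$ be the norm of $\Psi=\Psi(\sigma,h)$ on the whole of $\cV^N$, computed with $\|\cdot\|_{r_6}$. We have $\|\Psi\|\le C\eta$. The series $\sum_m\|J_m(kr)e^{im\theta}\|^2_{\mH^{p+1}(B_{r_6})}$ converges, so (\ref{Coeffs}) gives
\begin{equation}\label{Beta}
\sum_{j,m}|\beta_m^j|^2\le C\,\|\Psi\|^2 .
\end{equation}
The Green formula in $\Om(h^\sigma+h)$ yields $[u_{w_j},u_{w_l}]=[u_{w_j},\overline{u_{w_l}}]=0$. Expanding these identities, we find
\[
\Phi(w_j,w_l)=\Phi(w_l,w_j),\qquad
\Phi(w_j,\overline{w_l})-\overline{\Phi(w_l,\overline{w_j})}=-8i\sum_m\beta^j_m\overline{\beta^l_m} .
\]
For $\bV\in\cK$, the terms $b_{jl}$ therefore do not contribute to $\Psi[\bV]$, and
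\[
\Psi[\bV]=-4i\sum_{j,l,m}c_{jl}\,\beta^j_m\overline{\beta_m^l}.
\]
The projection onto $\cK$ is bounded. With (\ref{OnVprime}) and (\ref{Beta}), we get $\|\Psi\|\le C\|\Psi\|^2\le C\eta\|\Psi\|$. For $\eta$ small enough, this forces $\Psi=0$, and all the $\beta^j_m$ vanish. This ends the proof of Proposition \ref{PropExact}.

\section{Justification of asymptotics}\label{SecJustif}

\subsection{Proof of Proposition \ref{PropAsym}}\label{ParaLig}

In the $i$-th tube, we use the arclength $s\in[0;\ell_i]$, counted from $x_i'$, and the normal coordinate $t$, with $|t|<\eps c_i/2$. In these coordinates, the metric is Euclidean up to $O(\eps)$. We call \emph{mouths} the two ends of a tube. We denote by $\fa_\cL$ the contribution of the tubes to $\fa_{G^\eps}$ and by $\|\cdot\|_\cL$ the $\mH^1$-norm on them. In the fixed planar domains $\cC$ and $\cE\cap B_{r_7}$, traces of $\mH^1$ functions belong to $\mL^4$. So on each mouth $I$,
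\begin{equation}\label{Mouth}
\|v^0\|_{\mL^2(I)}\le C\eps^{1/4}\|v\|_{\mH^1(G^\eps)},\qquad\Big|\int_Iv^0\,dt\Big|\le C\eps^{3/4}\|v\|_{\mH^1(G^\eps)} .
\end{equation}

Let $v$ be an $\mH^1$ function in the chamber which is of class $\sC^1$ near the mouths. We extend it to $\hat v\in\mH^1(G^\eps)$ by zero in $\cE\times(-1;0)$ and, in the $i$-th tube, by
\begin{equation}\label{Hat}
\hat v(s,t,z):=v(x_i',z)\,\phi_i(s)+\big(v(0,t,z)-v(x_i',z)\big)\max(0,1-s/\eps),\qquad\phi_i(s):=\frac{\sin k(\ell_i-s)}{\sin k\ell_i}.
\end{equation}
In the norm $\|\cdot\|_\cL$, these two terms are bounded by $C\eps^{1/2}$ and $C\eps$ respectively, times the $\sC^1$-norm of $v$ near the mouths. For a function defined in $\cE\times(-1;0)$, we define $\hat v$ similarly, exchanging the two ends.

\medskip\noindent$\star$ \emph{Stability.} We claim that $\tilde\fa^\eps_0$ is invertible for small $\eps$, with a uniformly bounded inverse. By the splitting of Section \ref{SecSetting}, only the planar problem for $u^0$ matters. It is of Fredholm type with index zero. If the claim is false, there is a sequence of planar functions $u^\eps$, of norm one in $\mH^1(\om^\eps\cap B_{r_7})$, whose residuals tend to zero.

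Test with $\hat v$ for $v$ smooth. The weak limits of $u^\eps$ in $\cE$ and in $\cC$ solve the decoupled homogeneous problems. They vanish, in the chamber because of the terms $\mu_a$. In a tube, the functions $\eps^{1/2}u^\eps(s,\eps t)$ are bounded in $\mH^1$ of a fixed rectangle, and their derivatives in $t$ tend to zero. So a subsequence converges in $\mL^2$ to a function $\mathsf v(s)$. Testing with $\eps^{-1/2}\phi(s)$, where $\phi\in\sC_0^\infty(0;\ell_i)$, gives $\mathsf v''+k^2\mathsf v=0$. By (\ref{Mouth}), $\mathsf v(0)=\mathsf v(\ell_i)=0$. Since $\sin(k\ell_i)\neq0$, we get $\mathsf v=0$.

Thus $u^\eps\to0$ in $\mL^2$, which contradicts the G\aa rding inequality. The claim follows, and it extends to $|\tau|\le\tau_0$ by a Neumann series.

\medskip\noindent$\star$ \emph{Proof of (\ref{As1}) and (\ref{As2}).} By reflection in the wall and elliptic regularity, the $\sC^1$-norm of $\psi_f$ near the mouths is at most $C\|f\|$. We have
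\begin{equation}\label{Residual}
\tilde\fa^\eps_\tau(\hat\psi_f,v)-f(v)=\fa_\cL(\hat\psi_f,v),
\end{equation}
which is bounded by $C\eps^{1/2}\|f\|\,\|v\|_\cL$. With the stability estimate, this gives (\ref{As1}).

Let $Y^0_a(\tau)$ be the analogue of $Y^\eps_a(\tau)$ in the closed chamber. We have $Y_a^0(0)=W_a:=X_a\varphi_0$. The difference $Y^0_a(\tau)-W_a$ is $O(|\tau|)$ in $\mH^1$, and also in $\sC^1$ near the mouths. Testing with $W_b$ and using (\ref{Hadamard}), (\ref{Dual}), we find
\[
\delta_{ab}-\mu_b(Y_a^0(\tau))=\fb_{h_\tau}(Y^0_a(\tau),W_b)=\tau_{ab}+O(|\tau|^2).
\]
As in (\ref{Residual}), the residual of $\hat Y^0_a(\tau)$ is $\fa_\cL(\hat Y^0_a(\tau),\cdot)$. Hence $Y^\eps_a(\tau)-\hat Y_a^0(\tau)=O(\eps^{1/2})$ in $\mH^1(G^\eps)$, and (\ref{As2}) follows.

\medskip\noindent$\star$ \emph{Proof of (\ref{As3}).} Insert (\ref{Hat}) in $\fa_\cL$ and integrate by parts in $z$ and in $s$. Since $\phi_i''+k^2\phi_i=0$, we obtain
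\begin{equation}\label{Ends}
\fa_\cL(\hat W_a,v)=\sum_iX_a(x_i')\Big[\phi_i'(s)\int v^0(s,t)\,dt\Big]_{s=0}^{s=\ell_i}+O(\eps)\,\|v\|_\cL .
\end{equation}
By (\ref{Mouth}), this is $O(\eps^{3/4})\|v\|_{\mH^1(G^\eps)}$. So the residual of $\hat Y_a^0(\tau)$ is in fact $O(|\tau|\eps^{1/2}+\eps^{3/4})$, and
\[
\|Y_a^\eps(\tau)-\hat W_a\|_\cL\le C\,(|\tau|\eps^{1/2}+\eps^{3/4}).
\]
Now take $v=Y^\eps_a(\tau)$ in (\ref{Residual}). The first term equals $\mu_a(\hat\psi_f)=0$. Therefore
\[
f(Y_a^\eps(\tau))=-\fa_\cL(\hat W_a,\hat\psi_f)+O(|\tau|\eps+\eps^{5/4})\,\|f\| .
\]
Apply (\ref{Ends}) with $v=\hat\psi_f$, which vanishes at $s=0$. As $\phi_i'(\ell_i)=-k/\sin(k\ell_i)$, we get
\[
f(Y_a^\eps(\tau))=\eps\sum_i\frac{k\,c_i}{\sin(k\ell_i)}\,X_a(x_i')\,\psi^0_f(x_i)+O(|\tau|\eps+\eps^{5/4})\,\|f\| .
\]
By (\ref{Defy}) and (\ref{Measures}), the sum is $f(y_a')$. Since $f$ is arbitrary, this proves (\ref{As3}).\qed

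\subsection{Proof of Lemma \ref{LemRidges}}\label{ParaRidges}

We use twice a convergence argument in the spirit of Mosco \cite{Mosc69}. Let $G$ be a domain such that $\fa_G+\fb_{h_\tau}$ is invertible for all $\tau\in\mathcal T$. Let $G_n$ be domains which differ from $G$ only near $\Sigma$, with $G_n\setminus G$ of measure zero. Assume the following.
\begin{itemize}
\item[(a)] $\|u\|^2_{\mH^1(G_n)}\le C(\|\nabla u\|^2_{\mL^2(G_n)}+\|u\|^2_{\mL^2(F)})$, with $C$ independent of $n$.
\item[(b)] For all $v\in\mH^1(G)$, there are $v_n\in\mH^1(G_n)$ such that $\|v_n-v\|_{\mH^1(G_n\cap G)}\to0$.
\item[(c)] If $u_n$ is bounded in $\mH^1(G_n)$, then along a subsequence $u_n$ and $\nabla u_n$, extended by zero, converge weakly in $\mL^2$ to $u$ and $\nabla u$ for some $u\in\mH^1(G)$, and the traces converge strongly in $\mL^2(F)$.
\end{itemize}
Then $\fa_{G_n}+\fb_{h_\tau}$ is invertible for large $n$, and its response converges in norm to that of $\fa_G+\fb_{h_\tau}$, uniformly on $\mathcal T$.

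To see this, let $\tau_n\to\tau$ in $\mathcal T$, and let $u_n$ have norm one and residuals tending to zero. By (b) and (c), any limit of $u_n$ solves the homogeneous problem in $G$. Hence $u_n\to0$ in $\mL^2(F)$. This contradicts (a) and the inequality
\[
\re(\fa_{G_n}+\fb_{h_{\tau_n}})(u,\overline u)\ge\tfrac12\|\nabla u\|^2_{\mL^2(G_n)}-K\|u\|^2_{\mL^2(F)} .
\]
So the inverses exist and are uniformly bounded. Next, let $f_n$ converge weakly in $\mH^1(Q)^*$. By (b) and (c), the difference between the solutions in $G_n$ and in $G$, with parameter $\tau_n$ and source $f_n$, tends weakly to zero in the region $r_0<r<r_7$. There it is an outgoing solution of the homogeneous problem, so it tends to zero strongly in $\mH^1(Q)$. This gives the uniform convergence of the responses.

In both applications below, (a) follows by integration along vertical segments for $r>\rho$, together with the Poincar\'e inequality in a fixed neighbourhood of the structure.

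\medskip\noindent$\star$ \emph{Submerging the walls.} Take $G=G_{\rm w}$, and let $G_n$ be the domain $\Om(h_1)$ cut by the barriers $\Sigma\times[-1;-1/n]$. Then $\mH^1(G_n)$ is a closed subspace of $\mH^1(G)$, which gives (c). For (b), we may assume that $v$ is Lipschitz on each component of $G$. The curve $\Sigma\times\{0\}$ has zero capacity in $\R^3$. Multiplying $v$ by logarithmic cut-off functions, we approximate it by functions which vanish near this curve. These belong to $\mH^1(G_n)$ for large $n$. So we can fix $\delta>0$ such that the barriers $\Sigma\times[-1;-\delta]$ change the responses by less than $\eta/4$.

\medskip\noindent$\star$ \emph{Smoothing the barriers.} Let $G$ be the domain with these barriers, and set $G_n:=\Om(h_1+h_{2,n})$. Here $h_{2,n}$ is smooth, takes values in $[0;1-\delta]$, equals $1-\delta$ on $\Sigma$ and is supported within distance $1/n$ of $\Sigma$. Then $G_n\subset G$, so (b) holds by restriction. Every compact subset of $G$ lies in $G_n$ for large $n$, which identifies the weak limits in (c). The traces converge because, near $\Sigma$, all the $G_n$ contain the fixed layer $-\delta<z<0$. It remains to take $h_2=h_{2,n}$ with $n$ large.\qed

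\section{Conclusion and discussion}

We have shown that any fixed structure can be perfectly cloaked, at one frequency and for finitely many incident directions, by a smooth and compactly supported bathymetry. For a vertical cylinder and $N=1$, this is the existence statement suggested by the computations of \cite{PoNe14}. It also means that finitely many complete far field patterns at one frequency cannot certify that a given structure is absent, unless the surrounding bottom is known. The ligaments and the chamber play two roles. They bring the far field close to zero, and they make the linearised problem non degenerate, which it is not at the flat bottom.

The result is an existence theorem within the linear theory. Our ridges come very close to the free surface, the size of the chamber grows exponentially with $N$, and several constants are obtained by compactness. In particular, we do not claim that the families of bottoms used in \cite{PoNe14}, which are confined to a prescribed annulus, contain a perfect cloak. It would be interesting to know whether the cloak can be made of small amplitude by spreading it over a large area.

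Another natural question concerns several frequencies. The separation identity (\ref{Separate}) only requires distinct wave vectors. However, our chamber is tuned to one value of $K$, and a different device would be needed to approximate the model at several frequencies simultaneously.

\end{document}
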